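# The codimension-three conjecture for irregular holonomic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** The codimension-three conjecture predicts that a holonomic microdifferential system extends uniquely across an analytic subset of codimension at least three in its support. Kashiwara and Vilonen proved it for systems with a global lattice, in particular for regular ones, and left the irregular case open. We prove it for all holonomic systems. The subset need not be analytic: it suffices that its Hausdorff measure of real codimension four vanishes. We also show that the obstruction to extension in codimension two is topological. The proof splits a system into a meromorphic connection and a topological gluing datum, and controls the latter by exodromy with coefficients in categories.

## 1. Introduction

**Context.** Let $X$ be a complex manifold of dimension $n+1$, and let $\mathcal E$ be the sheaf of microdifferential operators on the projective cotangent bundle $P^*X$. Fix an open subset $\Omega\subset P^*X$ and a closed Legendrian analytic subset $\Lambda\subset\Omega$, so that $\dim\Lambda=n$. The holonomic $\mathcal E$-modules supported on $\Lambda$ form a stack $\mathrm{Hol}_\Lambda$.

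A morphism of holonomic modules is determined at the generic points of $\Lambda$, and it extends across analytic subsets of codimension two. Objects are subject to relations in codimension two; see [Br] for examples. The codimension-three conjecture, which dates from the late 1970s and is attributed to Kashiwara, says that no further condition appears. The main result on it is the following.

**Theorem 1** (Kashiwara–Vilonen, [KV, Theorem 1.2]). *Let $Y\subset\Lambda$ be a closed analytic subset of codimension at least three. Let $\mathcal M\in\mathrm{Hol}_\Lambda(\Omega\smallsetminus Y)$, and assume that $\mathcal M$ has an $\mathcal E(0)$-lattice defined on all of $\Omega\smallsetminus Y$. Then $\mathcal M$ extends uniquely to an object of $\mathrm{Hol}_\Lambda(\Omega)$.*

Regular holonomic modules have such lattices [KK], so Theorem 1 settles the regular case. Kashiwara and Vilonen point out that they do not know whether irregular modules have them. Their proof starts from the lattice, and to our knowledge the conjecture has remained open for irregular modules. An analogue of Theorem 1 for DQ-modules is due to Petit [Pe].

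**Main result.** We write $\mathcal H^d$ for the $d$-dimensional Hausdorff measure of any Hermitian metric.

**Theorem 2** (see Corollary 5.3.2). *Let $Y\subset\Lambda$ be a closed subset with $\mathcal H^{2n-4}(Y)=0$, for instance an analytic subset of codimension at least three. Then the restriction functor*
$$\mathrm{Hol}_\Lambda(\Omega)\longrightarrow\mathrm{Hol}_\Lambda(\Omega\smallsetminus Y)$$
*is an equivalence.*

This goes beyond Theorem 1 in two ways:

- it assumes neither regularity nor the existence of a lattice;
- it allows $Y$ to be non-analytic, which appears to be new even for regular modules.

The method also applies in codimension two, where extension can fail. Kashiwara and Kawai attach to each holonomic module $\mathcal M$ a regular one, $\mathcal M_{\rm reg}$, which retains only its topological information.

**Theorem 3** (see Theorem 5.3.1). *Let $Y\subset\Lambda$ be a closed analytic subset of codimension at least two. A module $\mathcal M\in\mathrm{Hol}_\Lambda(\Omega\smallsetminus Y)$ extends to an object of $\mathrm{Hol}_\Lambda(\Omega)$ if and only if $\mathcal M_{\rm reg}$ does.*

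As in [KV, §2], we work away from the zero section. The statements are local, so they hold on any complex contact manifold. We do not treat formal microdifferential modules. We also bypass the question of global lattices rather than answering it.

**Summary of the proof.** After a contact transformation, $\Lambda$ is the conormal variety of a hypersurface $H$. Every holonomic $\mathcal E$-module then comes locally from a $\mathcal D$-module. This lift is ambiguous by flat bundles, so the local lifts need not glue.

Our first step shows that the gluing problem is topological: lifting $\mathcal M$ is equivalent to lifting $\mathcal M_{\rm reg}$ (Theorem 3.2.1). The argument is an elementary gluing of abelian categories, in the spirit of MacPherson–Vilonen [MV].

The second step treats $\mathcal M_{\rm reg}$. Here we use the idea of Porta and Teyssier [PT] that exodromy holds for general coefficients, with sections over any open subset computed as a limit over exit paths. Taking coefficients in categories, we show that regular holonomic modules form a constructible stack. We then compute, one stratum at a time, the effect of removing a closed subset. On strata of codimension at least three the input is the regular case of Theorem 1, which we use and do not reprove. When $Y$ is analytic of codimension at least three, that input alone suffices for this step.

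These two steps lift $\mathcal M$ to a single $\mathcal D$-module outside a small closed subset of $H$. After a twist by a generic power of a vector field, this lift is the minimal extension of a meromorphic connection. The last step extends the connection, following Malgrange [Ma96, Ma04].

**Applications.** Exodromy shows that the obstruction in codimension two is locally constant along strata. This gives an extension theorem of Thullen type.

**Corollary 4** (see Corollary 6.1.1). *In the setting of Theorem 3, the module $\mathcal M$ extends as soon as $\mathcal M_{\rm reg}$ extends near one point of each $(n-2)$-dimensional irreducible component of $Y$.*

We also show that the $\mathcal D$-module lifts of any holonomic module are classified by exit paths (Corollary 6.2.1).

## 2. Microdifferential systems and constructible stacks

### 2.1. Holonomic modules

Our references are [SKK], [KK] and [Bj]. A module *extends* if it extends to a holonomic module supported on $\Lambda$. We denote by $\mathrm{Hol}^{\rm reg}_\Lambda\subset\mathrm{Hol}_\Lambda$ the substack of regular modules.

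**Recollection 2.1.1.** Let $Y\subset\Lambda$ be a closed analytic subset.

1. If $Y$ has codimension at least two, then $\mathrm{Hol}_\Lambda(\Omega)\to\mathrm{Hol}_\Lambda(\Omega\smallsetminus Y)$ is fully faithful [KV, §2].
2. If $Y$ has codimension at least three, then $\mathrm{Hol}^{\rm reg}_\Lambda(\Omega)\to\mathrm{Hol}^{\rm reg}_\Lambda(\Omega\smallsetminus Y)$ is an equivalence [KV, Theorem 1.1].

**Notation 2.1.2.** For a holonomic $\mathcal D$-module $M$, put $\mu M=\mathcal E\otimes_{\mathcal D}M$. The ring $\mathcal E$ is flat over $\mathcal D$, so $\mu$ is exact. The support of $\mu M$ is the projectivized characteristic variety of $M$. In particular, $\mu M=0$ if and only if $M$ is locally isomorphic to $\mathcal O^a$ for some $a$.

### 2.2. Regularization

Let $\mathcal D^\infty$ and $\mathcal E^\infty$ be the sheaves of operators of infinite order. We write $(-)^\infty$ for extension of scalars to them.

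**Recollection 2.2.1.** The following statements hold for $\mathcal E$-modules and for $\mathcal D$-modules.

1. The functor $(-)^\infty$ is exact and faithful, and $\mathcal O^\infty=\mathcal O$ [SKK].
2. It is fully faithful on regular holonomic modules [KK, Ch. VI].
3. For every holonomic $\mathcal M$ there is a regular holonomic $\mathcal M_{\rm reg}$ with $(\mathcal M_{\rm reg})^\infty\simeq\mathcal M^\infty$ [KK, Ch. V].

Thus $\mathcal M\mapsto\mathcal M_{\rm reg}$ is an exact and faithful morphism of stacks. It preserves supports, is the identity on regular modules, and commutes with quantized contact transformations. It also commutes with $\mu$, because $\mu$ preserves regularity and $(\mu M)^\infty=\mathcal E^\infty\otimes_{\mathcal D^\infty}M^\infty$.

**Lemma 2.2.2.** *Let $M$ be a germ of holonomic $\mathcal D$-module, and let $i\ge0$.*

1. *Regularization induces a bijection $\mathrm{Ext}^i_{\mathcal D}(M,\mathcal O)\to\mathrm{Ext}^i_{\mathcal D}(M_{\rm reg},\mathcal O)$ for $i=0,1$.*
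2. *The groups $\mathrm{Ext}^i_{\mathcal D}(\mathcal O,M)$ and $\mathrm{Ext}^i_{\mathcal D}(\mathcal O,M_{\rm reg})$ are isomorphic.*

*Proof.* By flatness and the equality $\mathcal O^\infty=\mathcal O$, the functor $(-)^\infty$ identifies both sides of (1) with $\mathrm{Ext}^i_{\mathcal D^\infty}(M^\infty,\mathcal O)$. This proves (1). For the same reason, $M$ and $M_{\rm reg}$ have isomorphic solution complexes. The de Rham complex of a holonomic module is dual to its solution complex, which gives (2). ∎

### 2.3. Generic position

**Definition 2.3.1.** A *standard chart* is an open subset $V\subset\mathbb C^n_z\times\mathbb C_t$ together with a closed Legendrian $\Lambda\subset P^*V$ such that $\partial_t$ is invertible on $\Lambda$ and the projection $q\colon\Lambda\to V$ is finite. Then $H=q(\Lambda)$ is a hypersurface, and $\Lambda$ is its conormal variety.

A quantized contact transformation carries any germ of Legendrian to a standard chart [KK, Corollary 1.6.4].

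**Notation 2.3.2.** In a standard chart, we define two stacks on $V$ by
$$\mathfrak D(U)=\{M\text{ holonomic over }\mathcal D_U : \operatorname{supp}\mu M\subset\Lambda\},\qquad \mathfrak E(U)=\mathrm{Hol}_\Lambda(P^*U).$$
Their substacks of regular modules are $\mathfrak D^{\rm reg}$ and $\mathfrak E^{\rm reg}$. Since $q$ is finite, the stalk $\mathfrak E_y$ is the product of the stalks of $\mathrm{Hol}_\Lambda$ at the points of $q^{-1}(y)$.

**Recollection 2.3.3** (generic position theorem). Let $\mathcal M$ be a germ at $p\in q^{-1}(y)$ of a holonomic module supported on $\Lambda$. Then $\mathcal M_p$ is a holonomic $\mathcal D_y$-module, the canonical map $\mathcal E_p\otimes_{\mathcal D_y}\mathcal M_p\to\mathcal M_p$ is an isomorphism, and $\mathcal E_{p'}\otimes_{\mathcal D_y}\mathcal M_p=0$ for every other point $p'\in P^*_yV$. No regularity is assumed. See [Bj, §8.6], and also [KK, Ch. V] and [KV, §2].

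### 2.4. Thin subsets

**Definition 2.4.1.** A closed subset $Y\subset\Lambda$ is *negligible* if $\mathcal H^{2n-4}(Y)=0$. For $n\le2$ this means that $Y$ is empty. We call $Y$ *thin* if it is negligible, or if it is analytic of codimension at least two.

Restriction to the complement of a thin subset is faithful. Indeed, a morphism that vanishes there has image supported on $Y$, whereas a nonzero holonomic module has support of dimension $n$.

**Observation 2.4.2.** In a standard chart, put $A=q(Y)$ and $Y^+=q^{-1}(A)$. These are closed sets, and they are analytic of dimension $\dim Y$ when $Y$ is analytic. If $Y$ is negligible, they are $\mathcal H^{2n-4}$-null, because $\Lambda$ is a countable union of submanifolds on each of which $q$ is an embedding.

To prove an extension theorem for all negligible subsets, or for all thin subsets, we may therefore work near one point of a standard chart and replace $Y$ by $Y^+$. For full faithfulness, this follows from the faithfulness just noted. Once full faithfulness is known, an extension of $\mathcal M|_{\Omega\smallsetminus Y^+}$ also extends $\mathcal M$, and local extensions glue.

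### 2.5. Exodromy

We write $\Pi_\infty(V,P)$ for the exit-path $\infty$-category of a conically stratified space [HA, Appendix A].

**Recollection 2.5.1** ([PT, Theorems 2 and 3]). Let $(V,P)$ be conically stratified with locally weakly contractible strata, and let $\mathcal C$ be a compactly generated $\infty$-category.

1. Constructible hypersheaves with values in $\mathcal C$ are equivalent to functors $\Pi_\infty(V,P)\to\mathcal C$. The sections over an open subset $U$ are the limit of the functor over $\Pi_\infty(U,P)$.
2. Constructible hypersheaves are closed under limits and colimits of hypersheaves.
3. A hypersheaf is constructible if and only if it inverts every inclusion of open subsets that induces an equivalence on exit-path categories.

We call such an inclusion an *exit equivalence*. We will take $\mathcal C$ to be the derived $\infty$-category $D(\mathbb C)$, or $\mathbf{Cat}_\infty$. Stacks of ordinary categories are truncated, so they are hypersheaves with values in $\mathbf{Cat}_\infty$.

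**Notation 2.5.2.** In a standard chart, we fix a complex analytic Whitney stratification of $V$ with connected strata, such that $H$ is a union of strata. We index it by dimension, and write $V_d$ for the union of the strata of dimension at most $d$.

By Thom–Mather theory [Mat], this stratification is conical. Each point has a basis of neighbourhoods $D\times C(L)$, where $D$ is a coordinate ball in its stratum and $C(L)$ is the open cone on the link.

## 3. Lifting to $\mathcal D$-modules

Throughout this section we work in a standard chart.

### 3.1. Saturated germs

Fix $y\in V$. By Recollection 2.3.3, the functor $\mu\colon\mathfrak D_y\to\mathfrak E_y$ has a fully faithful right adjoint
$$R\mathcal M=\bigoplus_{p\in q^{-1}(y)}\mathcal M_p .$$
The kernel and cokernel of the unit $T\to R\mu T$ are killed by $\mu$, so they are finite sums of copies of $\mathcal O$.

**Definition 3.1.1.** A germ $T\in\mathfrak D_y$ is *saturated* if the unit is an isomorphism. In that case $\mathrm{Hom}(M,T)=\mathrm{Hom}(\mu M,\mu T)$ for every $M\in\mathfrak D_y$.

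**Lemma 3.1.2.** *A germ $T$ is saturated if and only if $\mathrm{Hom}_{\mathcal D}(\mathcal O,T)=\mathrm{Ext}^1_{\mathcal D}(\mathcal O,T)=0$.*

*Proof.* By flatness, $\mathrm{Ext}^i_{\mathcal D}(\mathcal O,\mathcal M_p)=\mathrm{Ext}^i_{\mathcal E}(\mu\mathcal O,\mathcal M_p)=0$ for all $i$. So the condition is necessary.

Conversely, the first vanishing makes the unit injective. The second makes its cokernel $\mathcal O^b$ a direct summand of $R\mu T$. Since $\mathrm{Hom}_{\mathcal D}(\mathcal O,R\mu T)=0$, we get $b=0$. ∎

**Corollary 3.1.3.** *If $T$ is saturated, then so is $T_{\rm reg}$. Hence $(R\mathcal M)_{\rm reg}\simeq R(\mathcal M_{\rm reg})$, and $R$ preserves regularity.*

*Proof.* Combine Lemmas 3.1.2 and 2.2.2-(2). ∎

### 3.2. The cartesian square

**Theorem 3.2.1.** *The square of stacks on $V$*
$$\begin{array}{ccc}\mathfrak D&\xrightarrow{\ \mu\ }&\mathfrak E\\ {\scriptstyle\rm reg}\big\downarrow&&\big\downarrow{\scriptstyle\rm reg}\\ \mathfrak D^{\rm reg}&\xrightarrow{\ \mu\ }&\mathfrak E^{\rm reg}\end{array}$$
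*is cartesian.*

*Proof.* Stalks commute with fibre products and detect equivalences of stacks. So we work with germs at a point $y$.

We begin with full faithfulness. Let $M,M'\in\mathfrak D_y$, and let $f\colon M_{\rm reg}\to M'_{\rm reg}$ and $g\colon\mu M\to\mu M'$ satisfy $\mu f=g_{\rm reg}$. We need a morphism $M\to M'$ that induces both. It will be unique, since regularization is faithful.

Put $T'=R\mu M'$. Let $\eta\colon M'\to T'$ be the unit, with kernel $\mathcal O^a$ and image $I'$. Let $u\colon M\to T'$ be adjoint to $g$. The morphisms $u_{\rm reg}$ and $\eta_{\rm reg}\circ f$ have the same microlocalization, and their target is saturated by Corollary 3.1.3. Hence they are equal. The composite $M\to T'\to T'/I'$ therefore has zero regularization, so $u$ factors through $I'$.

Regularization maps the exact sequence
$$0\to\mathrm{Hom}(M,\mathcal O^a)\to\mathrm{Hom}(M,M')\to\mathrm{Hom}(M,I')\to\mathrm{Ext}^1(M,\mathcal O^a)$$
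to the corresponding sequence for the regularized modules. By Lemma 2.2.2-(1), it is bijective on the two outer terms. Since $f$ lifts $u_{\rm reg}$, the morphism $u$ lifts to some $w\colon M\to M'$. After correcting $w$ by an element of $\mathrm{Hom}(M,\mathcal O^a)$, we have $w_{\rm reg}=f$. Finally, $\eta w=u$ gives $\mu w=g$.

We turn to essential surjectivity. Let $N\in\mathfrak D_y^{\rm reg}$ and $\mathcal M\in\mathfrak E_y$, with an isomorphism $\theta\colon\mu N\simeq\mathcal M_{\rm reg}$. Put $T=R\mathcal M$. Since $T_{\rm reg}$ is saturated, $\theta$ comes from a morphism $v$ that fits in an exact sequence
$$0\to\mathcal O^a\to N\xrightarrow{\ v\ }T_{\rm reg}\to\mathcal O^b\to0 .$$
By Lemma 2.2.2-(1), the last map is the regularization of a morphism $T\to\mathcal O^b$. Its kernel $I$ satisfies $I_{\rm reg}=\operatorname{im}v$. By the same lemma, the extension $N$ of $I_{\rm reg}$ by $\mathcal O^a$ is the regularization of an extension $M$ of $I$ by $\mathcal O^a$.

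The composite $M\to I\to T$ induces an isomorphism $\mu M\simeq\mathcal M$, and its regularization is $v$. Thus $M$ maps to $(N,\mathcal M,\theta)$. ∎

## 4. Exodromy for regular holonomic systems

### 4.1. Constructibility

In generic position, regular holonomic modules are locally perverse sheaves modulo local systems [Wa, GMV]. Constructibility of such microlocal categories is a familiar principle; see for instance [Na]. The results of [PT] give a short proof of the form we need.

**Proposition 4.1.1.** *The stacks $\mathfrak D^{\rm reg}$ and $\mathfrak E^{\rm reg}$ are constructible for the stratification of Notation 2.5.2.*

*Proof.* Let $\widehat\Lambda\subset T^*V$ be the union of the zero section and the cone over $\Lambda$. It lies in the union of the conormal bundles of the strata. By the Riemann–Hilbert correspondence, $\mathfrak D^{\rm reg}$ is the stack of perverse sheaves with microsupport in $\widehat\Lambda$. All these sheaves are constructible for our stratification.

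Let $U\subset U'$ be an exit equivalence. By Recollection 2.5.1-(1) for $D(\mathbb C)$, restriction identifies constructible complexes on $U'$ with those on $U$. Moreover, every connected component $S$ of a stratum of $U'$ meets $U$.

Finiteness of stalks and perversity can be tested near one point of each $S$. The same is true of the condition on the microsupport. Indeed, the microsupport is a union of closures of conormal bundles $T^*_SV$ [KS, §8.5], and each $T_S^*V$ either lies in $\widehat\Lambda$ or meets it in a nowhere dense subset. Hence $\mathfrak D^{\rm reg}(U')\simeq\mathfrak D^{\rm reg}(U)$, and $\mathfrak D^{\rm reg}$ is constructible by Recollection 2.5.1-(3).

Let $\mathfrak W$ be the stack in groupoids whose objects are the arrows of $\mathfrak D^{\rm reg}$ inverted by $\mu$. This condition says that the kernel and cokernel have microsupport in the zero section. So the same argument shows that $\mathfrak W$ and $\mathfrak W\times[1]$ are constructible. Consider the commutative square
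$$\begin{array}{ccc}\mathfrak W\times[1]&\longrightarrow&\mathfrak D^{\rm reg}\\ \big\downarrow&&\big\downarrow{\scriptstyle\mu}\\ \mathfrak W&\longrightarrow&\mathfrak E^{\rm reg}.\end{array}$$
By Corollary 3.1.3, each functor $\mathfrak D^{\rm reg}_y\to\mathfrak E^{\rm reg}_y$ has a fully faithful right adjoint. It is therefore the $\infty$-categorical localization at the arrows that it inverts. This means that the square is a pushout on stalks, hence a pushout of $\mathbf{Cat}_\infty$-valued hypersheaves. We conclude by Recollection 2.5.1-(2). ∎

### 4.2. Removing a closed subset of a stratum

**Lemma 4.2.1.** *Let $\mathfrak F$ be a constructible stack of ordinary categories on a conical chart $W=D\times C(L)$, and let $T\subset D$ be closed. Then $\mathfrak F(W)\to\mathfrak F(W\smallsetminus T)$ is an equivalence in each of the following cases:*

1. *$D\smallsetminus T$ is nonempty, connected and simply connected;*
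2. *$D\smallsetminus T$ is nonempty, and $\mathfrak F(W)\to\mathfrak F(W\smallsetminus D)$ is fully faithful.*

*Proof.* Put $\mathsf A=\mathfrak F(W)$, $\mathsf B=\mathfrak F(W\smallsetminus D)$ and $K=\Pi_\infty(D\smallsetminus T)$. By exodromy, $\mathfrak F$ corresponds to a functor on $\Pi_\infty(D)\times\Pi_\infty(C(L),P)$. Since $D$ is contractible, this functor is pulled back from the second factor. The formula for sections then gives
$$\mathfrak F\big((D\smallsetminus T)\times C'\big)\simeq\mathrm{Fun}\big(K,\mathfrak F(D\times C')\big),$$
naturally in the open subset $C'\subset C(L)$.

Now cover $W\smallsetminus T$ by $(D\smallsetminus T)\times C(L)$ and $W\smallsetminus D$. The restriction functor becomes
$$\mathsf A\longrightarrow\mathrm{Fun}(K,\mathsf A)\times_{\mathrm{Fun}(K,\mathsf B)}\mathsf B .$$
In case (1), we have $\mathrm{Fun}(K,\mathsf A)\simeq\mathsf A$ and $\mathrm{Fun}(K,\mathsf B)\simeq\mathsf B$, because $\mathsf A$ and $\mathsf B$ are ordinary categories. In case (2), the target is the full subcategory of $\mathsf B$ on those objects whose constant $K$-diagram takes values in $\mathsf A$. As $K$ is nonempty, this subcategory is $\mathsf A$. ∎

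**Lemma 4.2.2.** *Let $D\subset\mathbb R^e$ be a ball with $e\geq2$, and let $T\subset D$ be closed with $\mathcal H^{e-2}(T)=0$. Then $D\smallsetminus T$ is nonempty, connected and simply connected.*

*Proof.* Let $\sigma\colon Q\to D$ be a piecewise linear map from a compact polyhedron of dimension at most two. The vectors $v$ such that $\sigma+v$ meets $T$ form a Lipschitz image of $T\times Q$, which has Lebesgue measure zero. So arbitrarily small translates of $\sigma$ avoid $T$. Apply this to a point, to paths, and to discs that fill loops in $D\smallsetminus T$. ∎

### 4.3. The regular case

**Theorem 4.3.1.** *If $Y\subset\Lambda$ is negligible, then $\mathrm{Hol}^{\rm reg}_\Lambda(\Omega)\to\mathrm{Hol}^{\rm reg}_\Lambda(\Omega\smallsetminus Y)$ is an equivalence.*

*Proof.* We may assume $n\ge3$. By Observation 2.4.2, it suffices to prove that $\mathfrak E^{\rm reg}(V)\simeq\mathfrak E^{\rm reg}(V\smallsetminus A)$ in every standard chart, for every closed $A\subset H$ with $\mathcal H^{2n-4}(A)=0$. Put $A_d=A\cap V_d$, so that $A_n=A$.

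By Recollection 2.1.1-(2), both $\mathfrak E^{\rm reg}(V)$ and $\mathfrak E^{\rm reg}(V\smallsetminus A_{n-3})$ restrict by an equivalence to $\mathfrak E^{\rm reg}(V\smallsetminus V_{n-3})$. It remains to show that
$$\mathfrak E^{\rm reg}(V\smallsetminus A_{d-1})\longrightarrow\mathfrak E^{\rm reg}(V\smallsetminus A_d)$$
is an equivalence for $d=n-2,\ n-1,\ n$.

This can be checked in small conical charts $W=D\times C(L)$ around the points of $A_d\smallsetminus A_{d-1}$. There $D$ has real dimension $2d$, and the set removed is $T=A\cap D$. By Proposition 4.1.1, we may apply Lemma 4.2.1.

If $d\ge n-1$, then $\mathcal H^{2d-2}(T)=0$, so case (1) holds by Lemma 4.2.2. If $d=n-2$, then $T$ has measure zero in $D$, and $q^{-1}(D)$ has codimension two in $\Lambda$. So case (2) holds by Recollection 2.1.1-(1). ∎

## 5. The extension theorem

### 5.1. Meromorphic connections

Let $H$ be a hypersurface in a complex manifold $V$ of dimension $\nu$. A *meromorphic connection* is a coherent $\mathcal O(*H)$-module with a flat connection. It is a holonomic $\mathcal D$-module. Conversely, if a holonomic module $M$ is a flat bundle outside $H$, then $M(*H)$ is a meromorphic connection.

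**Recollection 5.1.1.** We use the following theorems.

1. (Malgrange [Ma96]; see also [Ma04].) Every meromorphic connection $G$ contains a globally defined coherent $\mathcal O$-submodule $\mathcal L$ with $\mathcal L(*H)=G$. Passing to the double dual, we may take $\mathcal L$ reflexive.
2. (Trautmann, Frisch–Guenot, Siu; see [Si69, Theorem 5].) A reflexive coherent sheaf extends coherently across an analytic subset of codimension at least three.
3. (Siu [Si71].) Let $D\subset\mathbb C^{\nu-2}$ be a polydisc, let $D'\subset D$ be nonempty and open, and let $\Delta'\Subset\Delta\subset\mathbb C^2$ be concentric bidiscs. Put $\Sigma=D\times(\Delta\smallsetminus\overline{\Delta'})$. If $\mathcal L$ is reflexive and coherent on $\Sigma\cup(D'\times\Delta)$, then $\mathcal L|_\Sigma$ extends to a reflexive coherent sheaf on $D\times\Delta$.
4. (Shiffman [Sh].) Let $A$ be closed in an open subset of $\mathbb C^\nu$. If $\mathcal H^{2\nu-2}(A)=0$, then holomorphic functions extend across $A$. If $\mathcal H^{2\nu-3}(A)=0$, then through every point there is a complex $2$-plane that meets $A$ in an $\mathcal H^1$-null set.

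For analytic $A$, the next statement is due to Malgrange [Ma04]. We adapt his method to the other case.

**Proposition 5.1.2.** *Let $A\subset H$ be closed. Assume that $A$ is analytic of codimension at least three in $V$, or that $\mathcal H^{2\nu-6}(A)=0$. Then restriction is an equivalence between meromorphic connections on $V$ and on $V\smallsetminus A$, with poles along $H$.*

*Proof.* On a relatively compact open subset of a Stein manifold, a reflexive coherent sheaf is the kernel of a map $\mathcal O^a\to\mathcal O^b$. Its sections therefore obey the identity theorem, Hartogs' theorem, and the first part of Recollection 5.1.1-(4).

Fix a point of $A$, and choose a $2$-plane through it as in the second part of Recollection 5.1.1-(4). For almost every small radius, the boundary of the bidisc of that radius in the plane avoids $A$. So the point has arbitrarily small neighbourhoods $Q=D\times\Delta$, as in Recollection 5.1.1-(3), with $\overline\Sigma\cap A=\emptyset$.

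*Step 1. If $\mathcal L$ is reflexive and coherent on an open subset $W\subset V$, then every section $s$ of $\mathcal L(*H)$ over $W\smallsetminus A$ extends uniquely to $W$.*

Choose a small $Q\Subset W$ as above, and an equation $h$ of $H$ near $\overline Q$. By compactness of $\overline\Sigma$, some $h^ks$ is a section of $\mathcal L$ over $\Sigma$. By Hartogs' theorem it extends to a section $s'$ over $Q$. The sections $s$ and $h^{-k}s'$ agree on the connected set $Q\smallsetminus H$, hence on $Q\smallsetminus A$. Uniqueness holds because $\mathcal L$ is torsion-free.

*Step 2. Every reflexive coherent sheaf $\mathcal L$ on $V\smallsetminus A$ extends, near each point of $A$, to a reflexive coherent sheaf.*

If $A$ is analytic, this follows from Recollection 5.1.1-(2). Otherwise, note that the projection $A\cap Q\to D$ is proper. Its image $A'$ is closed and $\mathcal H^{2\nu-6}$-null. Recollection 5.1.1-(3), with $D'=D\smallsetminus A'$, gives a reflexive sheaf $\widetilde{\mathcal L}$ on $Q$ and an isomorphism $\mathcal L|_\Sigma\simeq\widetilde{\mathcal L}|_\Sigma$.

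This isomorphism and its inverse are sections over $\Sigma$ of reflexive sheaves defined on $Q\smallsetminus A$. They extend to $D'\times\Delta$ by Hartogs' theorem. They then extend to $Q\smallsetminus A$, because $\mathcal H^{2\nu-2}(A'\times\Delta)=0$. By the identity theorem they remain mutually inverse.

*Step 3. Conclusion.* Let $j\colon V\smallsetminus A\to V$ be the inclusion. By Recollection 5.1.1-(1) and Step 1, every meromorphic connection $G$ on $V$ satisfies $G=j_*j^*G$. This gives full faithfulness.

Now let $G=\mathcal L(*H)$ be a meromorphic connection on $V\smallsetminus A$, with $\mathcal L$ reflexive. By Steps 1 and 2, the sheaf $j_*G$ is locally isomorphic to $\widetilde{\mathcal L}(*H)$. So it is coherent over $\mathcal O(*H)$, and it inherits the flat connection of $G$. ∎

### 5.2. Non-resonance

A meromorphic connection $G$ has a minimal extension $G_{\min}=\operatorname{im}(G(!H)\to G)$. This is a holonomic module, and its formation is functorial and local. If a holonomic module $M$ is a flat bundle outside $H$, and has locally no nonzero submodule or quotient supported on $H$, then $M=M(*H)_{\min}$. We now arrange for this to hold for every lift.

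We return to a standard chart. Near a smooth point, $H$ is a graph $t=h(z)$, and we put $B_H=\mathcal D\,\delta(t-h(z))$.

**Definition 5.2.1.** A module $\mathcal M\in\mathfrak E(U)$ is *non-resonant* if, at a dense set of smooth points of $H\cap U$, its germ has no subquotient isomorphic to $\mu B_H$.

**Lemma 5.2.2.** *If $M\in\mathfrak D(U)$ and $\mu M$ is non-resonant, then $M=M(*H)_{\min}$.*

*Proof.* Suppose that, on some open subset, $M$ has a nonzero subquotient $N$ supported on $H$. The support of $\mu N$ is a nonempty union of components of $\Lambda$ over that subset. So $N$ is nonzero along a nonempty open part of the smooth locus of $H$. There, Kashiwara's equivalence shows that $N$ is locally a sum of copies of $B_H$. This contradicts non-resonance. ∎

For $\alpha\in\mathbb C$, conjugation by $\partial_t^\alpha$ is an automorphism of $\mathcal E$ near $\Lambda$, which quantizes the identity. It induces an autoequivalence $\mathcal M\mapsto\mathcal M^\alpha$ of the stack $\mathfrak E$ that commutes with regularization.

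**Lemma 5.2.3.** *For $\mathcal M\in\mathfrak E(U)$, the module $\mathcal M^\alpha$ is non-resonant for all but countably many $\alpha$.*

*Proof.* The twists of $\mu B_H$ are the simple holonomic modules generated by the elements $\partial_t^{\beta}\delta(t-h(z))$, for $\beta\in\mathbb C$. Two of them are isomorphic only if their orders differ by an integer [SKK]. A germ of $\mathcal M$ has finite length, so each smooth point of $H\cap U$ excludes only countably many values of $\alpha$. Apply this to a countable dense set of smooth points. ∎

### 5.3. The extension

**Theorem 5.3.1.** *Let $Y\subset\Lambda$ be thin. Then $\mathrm{Hol}_\Lambda(\Omega)\to\mathrm{Hol}_\Lambda(\Omega\smallsetminus Y)$ is fully faithful. A module $\mathcal M$ lies in its essential image if and only if $\mathcal M_{\rm reg}$ does.*

*Proof.* By Observation 2.4.2, we work near a point $x$ of a standard chart, with $Y=q^{-1}(A)$, and we shrink $V$ around $x$ freely. Since $\dim V=n+1$, the set $A$ satisfies the hypothesis of Proposition 5.1.2.

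*Full faithfulness.* We already know faithfulness. Let $\mathcal M,\mathcal M'\in\mathfrak E(V)$, and let $g\colon\mathcal M\to\mathcal M'$ be a morphism over $V\smallsetminus A$. By Lemma 5.2.3, we may assume that both modules are non-resonant. Choose lifts $M,M'\in\mathfrak D(V)$ whose germs at $x$ are saturated.

The morphism $g_{\rm reg}$ extends to $V$, by Theorem 4.3.1 or Recollection 2.1.1-(1). The germ of $M'_{\rm reg}$ at $x$ is saturated, so after shrinking $V$ this extension is $\mu f$ for some $f\colon M_{\rm reg}\to M'_{\rm reg}$.

By Theorem 3.2.1, the pair $(f,g)$ defines a morphism $w\colon M\to M'$ over $V\smallsetminus A$. By Proposition 5.1.2, the morphism $w(*H)$ extends to $V$. Passing to minimal extensions and using Lemma 5.2.2, we see that $w$ extends. Hence so does $g=\mu w$.

*Essential image.* If $\mathcal M$ extends, then so does $\mathcal M_{\rm reg}$. Conversely, let $\mathcal M\in\mathfrak E(V\smallsetminus A)$, and assume that $\mathcal M_{\rm reg}$ extends. After twisting, we may assume that $\mathcal M$ is non-resonant. Regularizing an extension of $\mathcal M_{\rm reg}$ gives a regular one. By Corollary 3.1.3, this regular extension lifts near $x$ to some $N\in\mathfrak D^{\rm reg}(V)$.

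Over $V\smallsetminus A$ we now have $\mu N\simeq\mathcal M_{\rm reg}$. Theorem 3.2.1 provides $M\in\mathfrak D(V\smallsetminus A)$ with $\mu M\simeq\mathcal M$. By Proposition 5.1.2, $M(*H)$ extends to a meromorphic connection $G$ on $V$. By Lemma 5.2.2, $G_{\min}$ extends $M$. Therefore $\mathcal N=\mu(G_{\min})$ is a holonomic module on $P^*V$ that agrees with $\mathcal M$ over $V\smallsetminus A$.

It remains to correct the support of $\mathcal N$. Let $\Lambda_0$ be the union of the components of $\operatorname{supp}\mathcal N$ that are not contained in $\Lambda$. These components lie over $A$. So $Z=\Lambda\cap\Lambda_0$ is an analytic subset of $Y$, and $\dim Z\le n-2$.

Outside $Z$, the module $\mathcal N$ is the direct sum of a part supported on $\Lambda$ and a part supported on $\Lambda_0$. By Recollection 2.1.1-(1), applied to $\Lambda\cup\Lambda_0$, the projector onto the first part extends to an idempotent endomorphism of $\mathcal N$. Its image is supported on $\Lambda$ and extends $\mathcal M$. ∎

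**Corollary 5.3.2.** *If $Y\subset\Lambda$ is negligible, then $\mathrm{Hol}_\Lambda(\Omega)\to\mathrm{Hol}_\Lambda(\Omega\smallsetminus Y)$ is an equivalence. In particular, the codimension-three conjecture holds for all holonomic $\mathcal E$-modules.*

*Proof.* Combine Theorems 5.3.1 and 4.3.1. ∎

## 6. Consequences

### 6.1. Propagation of extendability

**Corollary 6.1.1.** *Let $Y\subset\Lambda$ be a closed analytic subset of codimension at least two, and let $\mathcal M\in\mathrm{Hol}_\Lambda(\Omega\smallsetminus Y)$. Assume that each $(n-2)$-dimensional irreducible component of $Y$ has a point near which $\mathcal M_{\rm reg}$ extends. Then $\mathcal M$ extends to $\Omega$.*

*Proof.* Let $O\subset Y$ be the open set of points near which $\mathcal M_{\rm reg}$ extends. Let $Y^\circ$ be the locus where $Y$ is smooth of dimension $n-2$. By assumption, $O$ meets every connected component of $Y^\circ$. By Theorems 4.3.1 and 5.3.1, it suffices to show that $Y^\circ\subset O$. So it is enough to show that a small connected open subset $Y'\subset Y^\circ$ that meets $O$ is contained in $O$.

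Work in a standard chart, with a stratification for which $q(Y)$ is a union of strata. There is a nowhere dense analytic subset $Y''\subset Y'$ with the following property: near each $p\in Y'\smallsetminus Y''$, the sets $Y$ and $Y^+$ coincide, and $q$ identifies them with an open subset of a stratum.

Fix such a point $p$, and take a small conical chart $W=D\times C(L)$ around $q(p)$. Replace $\Lambda$ by the connected component of $q^{-1}(W)$ through $p$. Its image is still a union of connected components of strata, so Proposition 4.1.1 applies.

Let $W'=D'\times C_\varepsilon(L)$ be a smaller chart around any point of $D$. Both $W'\subset W$ and $W'\smallsetminus D'\subset W\smallsetminus D$ are exit equivalences. Hence $\mathcal M_{\rm reg}$ extends over $W'$ if and only if it extends over $W$.

It follows that $O$ meets the connected set $Y'\smallsetminus Y''$ in a nonempty open and closed subset. So $O$ contains $Y'\smallsetminus Y''$. Since $Y''$ is negligible, Theorem 4.3.1 gives $Y'\subset O$. ∎

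### 6.2. Lifts and exit paths

In a standard chart, let $\mathcal M\in\mathfrak E(V)$. Denote by $\mathrm{Lift}(\mathcal M)$ the stack of modules $M\in\mathfrak D$ equipped with an isomorphism $\mu M\simeq\mathcal M$.

**Corollary 6.2.1.** *The stack $\mathrm{Lift}(\mathcal M)$ is constructible for the stratification of Notation 2.5.2, which is independent of $\mathcal M$. In particular, if $U\subset V$ is an exit equivalence, then every lift of $\mathcal M$ over $U$ extends uniquely to $V$.*

*Proof.* By Theorem 3.2.1, $\mathrm{Lift}(\mathcal M)$ is the fibre of $\mathfrak D^{\rm reg}\to\mathfrak E^{\rm reg}$ over the section $\mathcal M_{\rm reg}$. The claim follows from Proposition 4.1.1 and Recollection 2.5.1-(2), (3). ∎

## References

- [Bj] J.-E. Björk, *Analytic $\mathcal D$-modules and applications*, Kluwer, 1993.
- [Br] T. Braden, *Perverse sheaves on Grassmannians*, Canad. J. Math. **54** (2002).
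- [GMV] S. Gelfand, R. MacPherson and K. Vilonen, *Microlocal perverse sheaves*, arXiv:math/0509440.
- [HA] J. Lurie, *Higher algebra*, 2017.
- [KK] M. Kashiwara and T. Kawai, *On holonomic systems of microdifferential equations III*, Publ. RIMS **17** (1981).
- [KS] M. Kashiwara and P. Schapira, *Sheaves on manifolds*, Grundlehren 292, Springer, 1990.
- [KV] M. Kashiwara and K. Vilonen, *Microdifferential systems and the codimension-three conjecture*, Ann. of Math. **180** (2014), 573–620.
- [Ma96] B. Malgrange, *Connexions méromorphes II: le réseau canonique*, Invent. Math. **124** (1996).
- [Ma04] B. Malgrange, *On irregular holonomic $\mathcal D$-modules*, Sémin. Congr. **8**, Soc. Math. France, 2004.
- [Mat] J. Mather, *Notes on topological stability*, Bull. Amer. Math. Soc. **49** (2012).
- [MV] R. MacPherson and K. Vilonen, *Elementary construction of perverse sheaves*, Invent. Math. **84** (1986).
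- [Na] D. Nadler, *Wrapped microlocal sheaves on pairs of pants*, arXiv:1604.00114.
- [Pe] F. Petit, *The codimension-three conjecture for holonomic DQ-modules*, arXiv:1406.7074.
- [PT] M. Porta and J.-B. Teyssier, *Topological exodromy with coefficients*, arXiv:2211.05004.
- [Sh] B. Shiffman, *On the removal of singularities of analytic sets*, Michigan Math. J. **15** (1968).
- [Si69] Y.-T. Siu, *Extending coherent analytic sheaves*, Ann. of Math. **90** (1969).
- [Si71] Y.-T. Siu, *A Hartogs type extension theorem for coherent analytic sheaves*, Ann. of Math. **93** (1971).
- [SKK] M. Sato, T. Kawai and M. Kashiwara, *Microfunctions and pseudo-differential equations*, Lecture Notes in Math. 287, Springer, 1973.
- [Wa] I. Waschkies, *The stack of microlocal perverse sheaves*, Bull. Soc. Math. France **132** (2004).
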